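\documentclass[reqno,a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{letterlemma}{Lemma}
\renewcommand{\theletterlemma}{\Alph{letterlemma}}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PB}{\mathrm{PB}}
\newcommand{\e}{\varepsilon}
\newcommand{\z}{\zeta}
\newcommand{\vp}{\varphi}

\begin{document}

\title[Functions of power bounded operators]{Functions of power bounded operators on Hilbert spaces: a problem of Peller and a conjecture of Pisier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a polynomial $P$ and $c\ge1$, let $\|P\|_{\PB_c}$ be the supremum of $\|P(T)\|$ over the Hilbert space operators $T$ whose powers are bounded by $c$. Peller asked whether these norms are equivalent for all $c>1$. We show that no two of them are, by exhibiting polynomials $P_K$ such that $\|P_K\|_{\PB_c}\asymp K^{\frac2\pi\arccos\frac1c}$ for every $c\ge1$. We also prove Pisier's conjecture that the spaces $M_d$ of multilinear Hankel--Schur multipliers are pairwise distinct: the sequence $n^{i}(\log\log n)^{-s}$ belongs to $M_d$ if and only if $s\ge d-1$.
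\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\D$ be the unit disc, $\T$ its boundary with the normalized arc length $dm$, and $\N_0=\N\cup\{0\}$. For $1\le c<\infty$, let $\PB_c$ be the class of operators $T$ on complex Hilbert spaces such that $\|T^n\|\le c$ for all $n\in\N_0$. This class induces the norm
$$
\|P\|_{\PB_c}=\sup_{T\in\PB_c}\|P(T)\|,\quad P(z)=\sum_n\widehat{P}(n)z^n,
$$
on the polynomials. Von Neumann's inequality says that $\|P\|_{\PB_1}=\|P\|_{H^\infty}$, while the work of Foguel and Lebow~\cite{Fo,Le} shows that the $H^\infty$-norm does not control the functions of a general power bounded operator. Peller~\cite{Pe} found upper estimates for $\|P\|_{\PB_c}$ in which $c$ appears only through the factor $c^2$; see \cite{ALZ} for recent analogues for semigroups. He asked whether \emph{the norms $\|\cdot\|_{\PB_c}$ are equivalent for all $c>1$}. His companion question on similarity was answered by Kalton and Le Merdy~\cite{KL}: for each $c$ there is a power bounded operator which is not similar to any member of $\PB_c$. This settles the versions with operator coefficients of the problems considered here, but not the scalar ones, and Peller's question is recorded as open in \cite[\S0]{Pi1}.

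Pisier~\cite{Pi1} approached the question by duality. For $\vp:\N_0\to\C$, write
$$
\langle P,\vp\rangle=\sum_n\widehat{P}(n)\vp(n),\qquad
\|\vp\|_{B_c}=\sup\left\{|\langle P,\vp\rangle|:\|P\|_{\PB_c}\le1\right\}.
$$
The space $B_c$ of sequences for which this norm is finite consists of the coefficients $\langle T^nx,y\rangle$ of the operators $T\in\PB_c$ \cite[\S1]{Pi1}. Further, for $d\in\N$, a sequence $\vp$ belongs to $M_d$ if there are Hilbert spaces $H_0,\ldots,H_d$, with $H_0=H_d=\C$, and bounded maps $\xi_t:\N_0\to B(H_t,H_{t-1})$ such that
\begin{equation}\label{eq:Md}
\vp(n_1+\cdots+n_d)=\xi_1(n_1)\xi_2(n_2)\cdots\xi_d(n_d),\quad n_1,\ldots,n_d\in\N_0.
\end{equation}
The norm $\|\vp\|_{M_d}$ is the infimum of $\prod_t\sup_n\|\xi_t(n)\|$. One has
$$
B_c\subset\cdots\subset M_3\subset M_2\subset M_1=\ell^\infty,
$$
and $M_2$ is the space of Hankel--Schur multipliers. Pisier conjectured that \emph{$M_d\ne M_{d+1}$ for all $d$}, and showed that this would answer Peller's question in the negative. He proved that $M_2\ne M_3$, and left open whether $M_3\ne M_4$, naming the lack of a good sufficient condition for membership in $M_3$ as the main obstacle. The analogue of the conjecture for free groups is proved in \cite{Pi2}. We know of no further progress on either of the two problems for $\N_0$.

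In this paper we solve both problems. The method has features in common with the work of Pel\'aez, R\"atty\"a and Wu~\cite{PRW} on integral operators mapping into $H^\infty$, which builds on the dual testing condition of \cite{CPPR}. There, the test functions are Cauchy transforms of measures on a radius, so their Maclaurin coefficients are moments. Positivity makes these coefficients monotone, and smoothness allows one to treat them as constants on each dyadic block. We test against the same kind of sequences, but let them oscillate from one block to the next. Such a sequence essentially sees only the largest term of a sum $n_1+\cdots+n_d$, and this turns both problems into questions about triangular truncations.

To state the first result, denote
$$
\alpha(c)=\frac2\pi\arccos\frac1c,\qquad \sigma_N(z)=\frac1N\sum_{n=0}^{N-1}z^n.
$$
The function $\alpha$ increases strictly from $\alpha(1)=0$ towards $1$.

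\begin{theorem}\label{th:Peller}
For each integer $K\ge2$, let
$$
P_K=\sum_{k=1}^K\left(\sigma_{K^{6k}}-\sigma_{K^{6k+2}}\right).
$$
Then, for each $1\le c<\infty$,
\begin{equation}\label{eq:main}
\|P_K\|_{\PB_c}\asymp K^{\alpha(c)},\quad K\ge2,
\end{equation}
with constants depending only on $c$. In particular, the norms $\|\cdot\|_{\PB_{c_1}}$ and $\|\cdot\|_{\PB_{c_2}}$ are not equivalent if $c_1\ne c_2$.
\end{theorem}

The lower estimate in \eqref{eq:main} is obtained in Section~\ref{sec:duality} from operators of the type used in \cite{KL}. The main point is the upper estimate, which has to hold for every $T\in\PB_c$. Because $\sigma_N$ has non-negative coefficients, the operators $\sigma_N(T)$ have norm at most $c$, and along a sparse sequence of indices they act almost like a nest of projections. The theorem of Helson and Szeg\H{o}~\cite{HS} then gives the exact exponent.

The same tools yield explicit sequences that separate the spaces $B_c$. Throughout, $i$ is the imaginary unit.

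\begin{theorem}\label{th:Bc}
Let $1\le c<\infty$, $0<s<\infty$ and
$$
\psi_s(n)=\frac{(n+2)^i}{(\log(n+2))^s},\quad n\in\N_0.
$$
Then $\psi_s\in B_c$ if $s>\frac2\pi\arcsin\frac1c$, and $\psi_s\notin B_c$ if $s<\frac2\pi\arcsin\frac1c$.
\end{theorem}

Theorems~\ref{th:Peller} and~\ref{th:Bc} are proved in Section~\ref{sec:Bc}. For the spaces $M_d$ the relevant scale is one logarithm finer, and the next result confirms Pisier's conjecture.

\begin{theorem}\label{th:Pisier}
Let $d\in\N$, $0\le s<\infty$ and
$$
\vp_s(n)=\frac{(n+2)^i}{(\log\log(n+4))^s},\quad n\in\N_0.
$$
Then $\vp_s\in M_d$ if and only if $s\ge d-1$. In particular, $M_d\ne M_{d+1}$ for all $d\in\N$.
\end{theorem}

We deduce Theorem~\ref{th:Pisier} from a sufficient condition for membership in $M_d$ and a necessary condition of the same order.

\begin{theorem}\label{th:Md}
Let $d\ge2$. There is a constant $C=C(d)>0$ for which the following statements hold.
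\begin{itemize}
\item[\rm(i)] If $F\in C^2([1,\infty))$ satisfies
$$
|F(x)|+x|F'(x)|+x^2|F''(x)|\le(\log\log(x+2))^{1-d},\quad x\ge1,
$$
then $\vp(n)=F(n+2)$ belongs to $M_d$ and $\|\vp\|_{M_d}\le C$.
\item[\rm(ii)] If $\vp\in M_d$ and $\sup_n(n+1)|\vp(n+1)-\vp(n)|<\infty$, then
$$
\liminf_{n\to\infty}|\vp(2n)-\vp(n)|(\log\log n)^{d-1}\le C\|\vp\|_{M_d}.
$$
\end{itemize}
\end{theorem}

The proof of (i) replaces $F$ on each dyadic block by a smooth function of compact support, as in \cite[Proposition~9]{PRW}. Part (ii) rests on a multilinear form of the logarithmic lower bound for the triangular truncation~\cite{KP}. Both are given in Section~\ref{sec:Md}, which is independent of Sections~\ref{sec:duality} and~\ref{sec:Bc}.

Finally, a word on notation. We write $a\lesssim b$, or $b\gtrsim a$, when $a\le Cb$ for a constant $C$ that depends only on fixed parameters such as $c$, $d$ and $s$, and $a\asymp b$ when both $a\lesssim b$ and $b\lesssim a$. The symbol $\mathbf 1[\,\cdot\,]$ equals $1$ if the condition in brackets holds and $0$ otherwise, and $0^0=1$.

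\section{Duality and moment sequences}\label{sec:duality}

This section provides the elements of $B_c$ that serve as test sequences. We begin with some direct consequences of the definitions. Clearly,
\begin{equation}\label{eq:trivial}
\|P\|_{H^\infty}\le\|P\|_{\PB_c}\le c\sum_n|\widehat{P}(n)|,\qquad \|z^2P\|_{\PB_c}\le c\|P\|_{\PB_c}.
\end{equation}
Hence, for $0\le\lambda\le1$ and any sequence $\vp$,
\begin{equation}\label{eq:trivialdual}
\|\{\lambda^n\}\|_{B_c}\le1,\qquad\|\vp\|_{B_c}\le\|\vp\|_{\ell^2},\qquad\|\vp(\cdot+2)\|_{B_c}\le c\|\vp\|_{B_c}.
\end{equation}
Since each $\langle P,\vp\rangle$ is a finite sum, the norm of $B_c$ also satisfies Minkowski's integral inequality.

For a weight $w$ on $\T$ we denote by $\langle\cdot,\cdot\rangle_w$ and $\|\cdot\|_w$ the inner product and the norm of $L^2(w\,dm)$. Given $c$, we set
$$
\rho=\rho(c)=\sqrt{1-c^{-2}}=\sin\frac{\pi\alpha(c)}2.
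$$

The sequence in the next result is the moment sequence of the measure $\sum_j(-r)^j\delta_{\lambda_j}$ on $[0,1]$. The operator in the proof, a monotone coefficient multiplier on a weighted Hardy space, is of the kind introduced in this context by Kalton and Le Merdy~\cite{KL}. We test it on two reproducing kernels.

\begin{proposition}\label{pr:moments}
Let $1\le c<\infty$, $0<r<1$ and $0\le\lambda_0\le\lambda_1\le\cdots\le1$. Then $\psi(n)=\sum_{j=0}^\infty(-r)^j\lambda_j^n$ satisfies
$$
\|\psi\|_{B_c}\le C(c)(1-r)^{\alpha(c)-1}.
$$
\end{proposition}

\begin{proof}
Let $\alpha=\alpha(c)$ and $h(z)=\left(\frac{1+z}{1-z}\right)^\alpha$. Then $h\in H^1$ because $\alpha<1$. On $\T$ we have $h=we^{\pm i\pi\alpha/2}$, where $w=|h|$. Since $\cos\frac{\pi\alpha}2=\frac1c$, it follows that $|w-h/c|=\rho w$.

Let $f$ be a polynomial and $j\in\N$. Put $f_1=Q_jf=\sum_{l\ge j}\widehat{f}(l)z^l$ and $f_2=f-f_1$. On $\T$ the product $f_1\overline{f_2}$ has only positive frequencies, so $\int_\T f_1\overline{f_2}h\,dm=0$. Therefore
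$$
|\langle f_1,f_2\rangle_w|=\left|\int_\T f_1\overline{f_2}\left(w-\frac hc\right)dm\right|\le\rho\|f_1\|_w\|f_2\|_w.
$$
This gives $\|f\|_w^2\ge(1-\rho^2)\|f_1\|_w^2$, that is, $\|Q_jf\|_w\le c\|f\|_w$.

Define $T$ on polynomials by $Tz^j=\lambda_jz^j$. Summation by parts gives
$$
T^nf=\lambda_0^nf+\sum_{j\ge1}(\lambda_j^n-\lambda_{j-1}^n)Q_jf.
$$
The coefficients here are non-negative and their sum is at most $1$. Thus $T$ extends to an operator in $\PB_c$ on the closure $H$ of the polynomials in $L^2(w\,dm)$.

Let $a=\sqrt r$ and $x(z)=(1+az)^{-1}\in H$. By Cauchy's formula and the Cauchy--Schwarz inequality, evaluation at $a$ extends to a functional on $H$ of norm at most $\|(1-az)^{-1}\|_{1/w}$. Moreover,
$$
\|x\|_w^2=\|(1-az)^{-1}\|_{1/w}^2=\int_\T\frac{|1-\z|^\alpha}{|1+\z|^\alpha|1-a\z|^2}\,dm(\z)\lesssim(1-r)^{\alpha-1}.
$$
For each polynomial $P$ we have $(P(T)x)(a)=\sum_j(-r)^jP(\lambda_j)=\langle P,\psi\rangle$. Hence $|\langle P,\psi\rangle|\lesssim(1-r)^{\alpha-1}\|P\|_{\PB_c}$, as claimed.
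\end{proof}

\section{The norms $\|\cdot\|_{\PB_c}$ and the spaces $B_c$}\label{sec:Bc}

Our aim here is to prove Theorems~\ref{th:Peller} and~\ref{th:Bc}. We need the following form of the Helson--Szeg\H{o} theorem~\cite{HS}; see also \cite[Chapter~IV, Section~3]{Ga}.

\begin{letterlemma}\label{le:HS}
Let $w\not\equiv0$ be a non-negative trigonometric polynomial and $0\le\rho<1$. Assume that $|\langle f_1,f_2\rangle_w|\le\rho\|f_1\|_w\|f_2\|_w$ for all trigonometric polynomials $f_1$ and $f_2$ with frequencies in $[1,\infty)$ and $(-\infty,0]$, respectively. Then there is $h\in H^\infty$ such that $|w-h|\le\rho w$ almost everywhere on $\T$.
\end{letterlemma}

We recall the argument, since the constant matters. Write $w=|q|^2$ with an outer polynomial $q$. Each $F\in zH^1$ factors as $F_1F_2$, where $F_1\in zH^2$, $F_2\in H^2$ and $\|F\|_{H^1}=\|F_1\|_{H^2}\|F_2\|_{H^2}$. Approximating $F_1$ by $qf_1$ and $F_2$ by $q\overline{f_2}$, we get $|\int_\T F\,\overline{q}q^{-1}\,dm|\le\rho\|F\|_{H^1}$. By the Hahn--Banach theorem there is $g\in H^\infty$ with $|\overline{q}/q-g|\le\rho$ on $\T$, and $h=gq^2$ has the required property.

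The next lemma is an upper estimate for basic sequences in a Hilbert space. Estimates of this type with some exponent smaller than $1$ go back to \cite{MS,GG}; see also \cite{Ni}. We need the exact exponent, and therefore include a proof.

\begin{lemma}\label{le:basic}
Let $1<c<\infty$, and let $u_1,\ldots,u_K$ be vectors in a Hilbert space such that
\begin{equation}\label{eq:basic}
\Big\|\sum_{k=l}^K\beta_ku_k\Big\|\le c\Big\|\sum_{k=1}^K\beta_ku_k\Big\|,\quad 1\le l\le K,\quad\beta_1,\ldots,\beta_K\in\C.
\end{equation}
Then
$$
\Big\|\sum_{k=1}^Ku_k\Big\|^2\le100\,c^2K^{\alpha(c)}\sum_{k=1}^K\|u_k\|^2.
$$
\end{lemma}

\begin{proof}
We may assume that some $u_k\ne0$. Let $r=e^{-1/K}$, $Z(z)=\sum_kr^{-k}z^ku_k$ and $w=\|Z\|^2$ on $\T$. For a trigonometric polynomial $f$, Parseval's formula gives
$$
\|f\|_w^2=\int_\T\|fZ\|^2\,dm=\sum_{l\in\Z}\Big\|\sum_{k=1}^K\widehat{f}(l-k)r^{-k}u_k\Big\|^2.
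$$
Removing the positive frequencies of $f$ restricts the inner sum to $k\ge l$. Hence \eqref{eq:basic} yields $\|f_2\|_w\le c\|f_1+f_2\|_w$ for all $f_1$ and $f_2$ as in Lemma~\ref{le:HS}. Minimizing over the scalar multiples of $f_1$, we obtain the hypothesis of that lemma with $\rho=\rho(c)$.

Let $h$ be the function it provides, and let $W>0$ be the Poisson integral of $w$. Then $|W-h|\le\rho W$ in $\D$, and consequently
$$
(1-\rho)W\le|h|\le2W,\qquad|\arg h|\le\arcsin\rho=\frac{\pi\alpha}2,
$$
where $\alpha=\alpha(c)$. Thus $h^{1/\alpha}$ has non-negative real part, and the Schwarz--Pick lemma gives
$$
|h(r)|\le\left(\frac{1+r}{1-r}\right)^\alpha|h(0)|\le3K^\alpha|h(0)|.
$$
Since $\|Z\|^2$ is subharmonic, we conclude that
$$
\Big\|\sum_ku_k\Big\|^2=\|Z(r)\|^2\le W(r)\le\frac{6K^\alpha}{1-\rho}W(0).
$$
It remains to note that $W(0)\le e^2\sum_k\|u_k\|^2$ and $(1-\rho)^{-1}\le2c^2$.
\end{proof}

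For a fixed $K\ge2$, denote
$$
A_j=\sigma_{K^{2j}},\qquad D_k=A_{3k}-A_{3k+1},
$$
so that $P_K=\sum_{k=1}^KD_k$. The polynomials $A_{3l-1}$ do not occur in $P_K$. They will be used to separate its blocks.

\begin{proposition}\label{pr:upper}
Let $1\le c<\infty$. Then
$$
\Big\|\sum_{k=1}^K\e_kD_k\Big\|_{\PB_c}\le C(c)K^{\alpha(c)}
$$
for all $K\ge2$ and all $\e_1,\ldots,\e_K\in\overline{\D}$.
\end{proposition}

\begin{proof}
Let $T\in\PB_c$ act on $H$, and write $\alpha=\alpha(c)$. By \eqref{eq:trivial}, $\|A_j(T)\|\le c$ and $\|D_k(T)\|\le2c$. If $n<M\le N$, the absolute values of the coefficients of $(z^n-1)\sigma_N$ add up to $2n/N$. Averaging over $n$ shows that the corresponding sum for $\sigma_M\sigma_N-\sigma_N$ is at most $M/N$. Therefore
$$
\|A_j(T)A_{j'}(T)-A_{j'}(T)\|\le cK^{-2},\quad j<j'.
$$
If $k\ge l$, then $3l-1<3k$, and if $k<l$, then $3k+1<3l-1$. In both cases we obtain
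\begin{equation}\label{eq:separate}
\big\|A_{3l-1}(T)D_k(T)-\mathbf 1[k\ge l]D_k(T)\big\|\le2cK^{-2},\quad 1\le k,l\le K.
\end{equation}

Let $v_1,\ldots,v_K\in H$. To absorb the error in \eqref{eq:separate}, consider
$$
u_k=\left(D_k(T)v_k,\,K^{-1/2}\|v_k\|e_k\right)\in H\oplus\C^K,
$$
where $\{e_k\}$ is the standard basis. If $U=\sum_k\beta_ku_k$, then
$$
\sum_k|\beta_k|\|v_k\|\le K^{1/2}\Big(\sum_k|\beta_k|^2\|v_k\|^2\Big)^{1/2}\le K\|U\|.
$$
Let $S_l$ be the direct sum of $A_{3l-1}(T)$ and the orthogonal projection onto the span of $e_l,\ldots,e_K$. Then $\|S_l\|\le c$, and \eqref{eq:separate} implies
$$
\Big\|\sum_{k\ge l}\beta_ku_k\Big\|\le\|S_lU\|+2cK^{-2}\sum_k|\beta_k|\|v_k\|\le c\left(1+\frac2K\right)\|U\|.
$$
Thus Lemma~\ref{le:basic} applies with the constant $c_K=c(1+2/K)\le2c$. The function $\arccos$ is H\"older continuous of order $\frac12$, so $\alpha(c_K)-\alpha\lesssim K^{-1/2}$ and $K^{\alpha(c_K)}\lesssim K^\alpha$. We have shown that
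\begin{equation}\label{eq:synthesis}
\Big\|\sum_{k=1}^KD_k(T)v_k\Big\|^2\lesssim K^\alpha\sum_{k=1}^K\left(\|D_k(T)v_k\|^2+\frac{\|v_k\|^2}K\right).
\end{equation}

In particular, the row operator $(D_1(T),\ldots,D_K(T))$ has norm $\lesssim K^{\alpha/2}$. The same is true for $T^*\in\PB_c$. Since $D_k(T^*)^*=D_k(T)$, taking adjoints gives
\begin{equation}\label{eq:analysis}
\sum_{k=1}^K\|D_k(T)x\|^2\lesssim K^\alpha\|x\|^2,\quad x\in H.
\end{equation}
Now choose $v_k=\e_kx$ in \eqref{eq:synthesis} and apply \eqref{eq:analysis}. The result is $\|\sum_k\e_kD_k(T)x\|^2\lesssim K^{2\alpha}\|x\|^2$, with a constant that depends only on $c$.
\end{proof}

With these two propositions at hand we turn to the theorems.

\medskip

\noindent\emph{Proof of} Theorem~\ref{th:Peller}. The upper estimate is Proposition~\ref{pr:upper} with $\e_k=1$. For the lower one, let
$$
\lambda_{2k-2}=1-K^{-(6k-1)},\qquad\lambda_{2k-1}=1-K^{-(6k+1)},\quad 1\le k\le K,
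$$
and $\lambda_j=1$ for $j\ge2K$. This sequence is non-decreasing. For $0\le\lambda<1$ we have
$$
0\le1-\sigma_N(\lambda)\le N(1-\lambda),\qquad 0\le\sigma_N(\lambda)\le\frac1{N(1-\lambda)}.
$$
Hence $|\sigma_{K^\nu}(1-K^{-l})-\mathbf 1[\nu<l]|\le K^{-|\nu-l|}$ whenever $\nu$ is even and $l$ is odd. The sum of these errors over all even $\nu$ is at most $3/K$. Therefore
$$
|P_K(\lambda_{2k-2})|\le\frac3K,\qquad|P_K(\lambda_{2k-1})-1|\le\frac3K,\quad 1\le k\le K,
$$
while $P_K(1)=0$. Let $\psi$ be the sequence of Proposition~\ref{pr:moments} with $r=e^{-1/K}$. Then
$$
e^{-2}K-6\le\Big|\sum_j(-r)^jP_K(\lambda_j)\Big|=|\langle P_K,\psi\rangle|\lesssim K^{1-\alpha(c)}\|P_K\|_{\PB_c}.
$$
This gives the lower estimate for $K\ge100$, and the remaining finitely many $P_K$ are non-zero. The last assertion of the theorem follows because $\alpha$ is strictly increasing.
\hfill$\Box$

\medskip

\noindent\emph{Proof of} Theorem~\ref{th:Bc}. Let $\alpha=\alpha(c)$, so that $\frac2\pi\arcsin\frac1c=1-\alpha$.

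Assume first that $s>1-\alpha$. Put $\eta_t(n)=(n+2)^{i-t}$ for $t>0$, and $\lambda(u)=\exp(-e^{-u})$ for real $u$. The substitution $v=e^{-u}$ shows that
$$
\Gamma(t-i)\eta_t(n)=\int_{-\infty}^\infty\lambda(u)^{n+2}e^{(i-t)u}\,du.
$$
Let $0<t\le1$. By \eqref{eq:trivialdual}, the integral over $(-\infty,0)$ defines a sequence whose $B_c$-norm is at most $\int_{-\infty}^0\lambda(u)^2e^{-u}\,du\le1$. The integral over $(0,\infty)$ equals
$$
\int_0^\pi e^{(i-t)u}\sum_{j=0}^\infty\left(-e^{-\pi t}\right)^j\lambda(u+\pi j)^{n+2}\,du.
$$
Its $B_c$-norm is $\lesssim t^{\alpha-1}$ by Proposition~\ref{pr:moments} and \eqref{eq:trivialdual}. Since $1/\Gamma$ is entire, we get $\|\eta_t\|_{B_c}\lesssim t^{\alpha-1}$ for $0<t\le1$. For $t\ge1$ we have $\|\eta_t\|_{B_c}\le\|\eta_t\|_{\ell^2}\lesssim2^{-t}$. Finally, $\Gamma(s)\psi_s=\int_0^\infty\eta_t\,t^{s-1}\,dt$, and hence
$$
\|\psi_s\|_{B_c}\lesssim\int_0^1t^{s+\alpha-2}\,dt+\int_1^\infty2^{-t}t^{s-1}\,dt<\infty.
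$$

Conversely, assume that $\psi_s\in B_c$. Comparing the sum with an integral and integrating by parts, we find that
$$
\langle\sigma_N,\psi_s\rangle=\frac{N^i}{(1+i)(\log N)^s}(1+o(1)),\quad N\to\infty.
$$
Restrict $K$ to the infinite set of integers with $\operatorname{Re}K^{2i}\le0$. For these, $|1-\theta K^{2i}|\ge1$ for all $\theta>0$. Therefore, if $K$ is large enough,
$$
|\langle D_k,\psi_s\rangle|\gtrsim(\log K^{6k})^{-s}\gtrsim(K\log K)^{-s},\quad 1\le k\le K.
$$
Proposition~\ref{pr:upper}, with suitable unimodular $\e_k$, now yields
$$
K(K\log K)^{-s}\lesssim\sum_{k=1}^K|\langle D_k,\psi_s\rangle|\lesssim K^\alpha\|\psi_s\|_{B_c}.
$$
Letting $K\to\infty$ we obtain $s\ge1-\alpha$, and the proof is complete.
\hfill$\Box$

\section{The spaces $M_d$}\label{sec:Md}

In this section we prove Theorem~\ref{th:Md}, and then Theorem~\ref{th:Pisier}. Let $d\ge2$. For a function $R$ on a product $X_1\times\cdots\times X_d$ of sets, let $\|R\|_\M$ be the infimum of $\prod_t\sup_x\|\xi_t(x)\|$ over the factorizations $R(x_1,\ldots,x_d)=\xi_1(x_1)\cdots\xi_d(x_d)$ of the type \eqref{eq:Md}. Thus $\|\vp\|_{M_d}=\|\vp(n_1+\cdots+n_d)\|_\M$. We use the following standard properties.
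\begin{itemize}
\item[(a)] The norm is countably subadditive, and submultiplicative for pointwise products. To see the former, normalize the inner factors to have norm at most $1$ and the two outer ones to have equal bounds, and take direct sums. For the latter take tensor products.
\item[(b)] The norm does not increase when each variable $x_t$ is replaced by a function of a new variable $y_t$.
\item[(c)] A function of one of the variables has norm at most its supremum. A function of two of them of the form $\langle a(x_t),b(x_p)\rangle$ has norm at most $\sup\|a\|\sup\|b\|$; one inserts identity operators in the remaining positions.
\item[(d)] A function on $\{1,\ldots,K\}^d$ has norm at most $K^d$ times its supremum.
\end{itemize}

Let $L_k=\lfloor\log_2k\rfloor+1$ for $k\in\N$. The first lemma is a weighted version of the usual upper bound for the triangular truncation.

\begin{lemma}\label{le:triangle-upper}
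Let $\chi(j,k)$ be either $\mathbf 1[j\le k]$ or $\mathbf 1[j<k]$. Then there are bounded sequences $\{a_j\}$ and $\{b_k\}$ in a Hilbert space such that $\chi(j,k)/L_k=\langle a_j,b_k\rangle$ for all $j,k\in\N$.
\end{lemma}

\begin{proof}
We have $\chi(j,k)=\mathbf 1[L_j<L_k]+\mathbf 1[L_j=L_k]\chi(j,k)$, and it suffices to treat the two terms separately. In $\ell^2$,
$$
\frac{\mathbf 1[L_j<L_k]}{L_k}=\Big\langle\sum_{l>L_j}\frac{e_l}l,\,e_{L_k}\Big\rangle.
$$
If $L_j=L_k=l$, then $\chi(j,k)=\int_\T E_l(\z)\z^{j-k}\,dm(\z)$, where $E_l(\z)$ is the sum of $\z^\nu$ over $0\le\nu<2^l$, or over $1\le\nu<2^l$. Since $\|E_l\|_{L^1}\lesssim l$, on this block $\chi(j,k)/l$ is the inner product of two uniformly bounded families in $L^2(\T)$. Using mutually orthogonal copies of $L^2(\T)$ for different $l$ finishes the proof.
\end{proof}

The second lemma is the key to the lower bounds. For $m=1$ it is the classical estimate of Kwapie\'n and Pe\l czy\'nski~\cite{KP}.

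\begin{lemma}\label{le:triangle-lower}
Let $m,N\in\N$ and $K=2mN$. On $\{1,\ldots,K\}^{m+1}$, define
$$
\Delta(k_0,k_1,\ldots,k_m)=\mathbf 1[\max\{k_1,\ldots,k_m\}\le k_0].
$$
Then $(\log N)^m\le C(m)\|\Delta\|_\M$.
\end{lemma}

\begin{proof}
If $G_1,\ldots,G_m$ are $K\times K$ matrices and $x,y\in\C^K$, then
\begin{equation}\label{eq:chain}
\Big|\sum_{k_0,\ldots,k_m}\Delta(k_0,\ldots,k_m)\,y_{k_0}G_1(k_0,k_1)\cdots G_m(k_{m-1},k_m)x_{k_m}\Big|
\le\|\Delta\|_\M\|x\|\|y\|\prod_{t=1}^m\|G_t\|.
\end{equation}
Indeed, if $\Delta=\xi_0(k_0)\cdots\xi_m(k_m)$, the sum is the product
$$
Y(G_1\otimes I)\Xi_1(G_2\otimes I)\cdots\Xi_{m-1}(G_m\otimes I)X,
$$
where $Y$ is the row $(y_k\xi_0(k))_k$, $X$ is the column $(x_k\xi_m(k))_k$, and $\Xi_t=\bigoplus_k\xi_t(k)$.

Let $P_+$ be the Riesz projection, and let $\mathcal T_gf=P_+(gf)$ be the Toeplitz operator with symbol $g$. Take trigonometric polynomials $g_1,\ldots,g_m$ whose degrees add up to at most $mN$. The value at $z=1$ of the polynomial $\mathcal T_{g_m}\cdots\mathcal T_{g_1}1$ is
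$$
J=\sum_{n_1,\ldots,n_m\ge0}\widehat{g_1}(n_1)\widehat{g_2}(n_2-n_1)\cdots\widehat{g_m}(n_m-n_{m-1}),
$$
and only indices $n_t\le mN$ contribute. In \eqref{eq:chain} choose $G_t(j,k)=\widehat{g_t}(j-k)$, $x_k=1$ and $y_k=\mathbf 1[k>mN]$. For each $k_0>mN$, the substitution $n_t=k_0-k_t$ shows that the sum over $k_1,\ldots,k_m$ equals $J$. Since $\|G_t\|\le\|g_t\|_{L^\infty}$ and $\|x\|\|y\|=\sqrt2\,mN$, we deduce
\begin{equation}\label{eq:Toeplitz}
|(\mathcal T_{g_m}\cdots\mathcal T_{g_1}1)(1)|\le\sqrt2\,\|\Delta\|_\M\prod_{t=1}^m\|g_t\|_{L^\infty}.
\end{equation}

Now let $\ell(z)=\sum_{n=1}^Nz^n/n$, and $g=\ell-\overline{\ell}$ on $\T$. The partial sums of $\sum_n\frac{\sin n\theta}n$ are uniformly bounded, so $\|g\|_{L^\infty}$ is bounded by an absolute constant. For $j\ge1$ the function $(\ell-g)^j=\overline{\ell}^{\,j}$ has only negative frequencies. Expanding it and applying $P_+$, we obtain
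$$
\ell^j=\sum_{l=1}^j(-1)^{l-1}\binom jl\,\mathcal T_{g^l}\big(\ell^{j-l}\big).
$$
By induction, $\ell^m$ is a linear combination, with coefficients depending only on $m$, of the polynomials
$$
\mathcal T_{g^{l_m}}\cdots\mathcal T_{g^{l_1}}1,\qquad l_1,\ldots,l_m\in\N_0,\quad l_1+\cdots+l_m=m.
$$
Here $\mathcal T_{g^0}$ is the identity. The estimate \eqref{eq:Toeplitz} applies to each of them, and hence $(\log N)^m\le\ell(1)^m\le C(m)\|\Delta\|_\M$.
\end{proof}

\noindent\emph{Proof of} Theorem~\ref{th:Md}. (i). We split according to the largest variable, as in the theory of paraproducts~\cite{CM}. Let $\kappa(n)=\lfloor\log_2(n+2)\rfloor\ge1$. If $k=\max_t\kappa(n_t)$, then
\begin{equation}\label{eq:range}
1\le2^{-k}(n_1+\cdots+n_d+2)\le2d.
\end{equation}
Fix a $C^\infty$-function $\Phi$, supported in $(\frac12,3d)$ and equal to $1$ on $[1,2d]$, and set $F_k(y)=\Phi(y)F(2^ky)$ for $k\in\N$. We have $\log\log(2^ky+2)\asymp L_k$ on the support of $\Phi$, so the hypothesis gives $\sup|F_k|+\sup|F_k''|\lesssim L_k^{1-d}$. Expanding $F_k$ in a Fourier series on $[0,4d]$, we get
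$$
F_k(y)=L_k^{1-d}\sum_{\tau\in\frac\pi{2d}\Z}\gamma_k(\tau)e^{i\tau y},\quad 0\le y\le4d,\qquad\sup_k|\gamma_k(\tau)|\lesssim\frac1{1+\tau^2}.
$$

For $t\ne p$, let $\chi_{t,p}(j,k)$ be $\mathbf 1[j<k]$ if $t<p$, and $\mathbf 1[j\le k]$ if $t>p$. Then $\prod_{t\ne p}\chi_{t,p}(\kappa(n_t),\kappa(n_p))$ equals $1$ precisely when $p$ is the first index at which $\kappa(n_t)$ attains its maximum. Together with \eqref{eq:range}, this yields
\begin{equation}\label{eq:paraproduct}
\vp(n_1+\cdots+n_d)=\sum_{p=1}^d\sum_\tau\Theta_\tau(n_p)\prod_{t\ne p}R_{t,p,\tau}(n_t,\kappa(n_p)),
\end{equation}
where
$$
\Theta_\tau(n)=\gamma_{\kappa(n)}(\tau)e^{i\tau(n+2)2^{-\kappa(n)}},\qquad
R_{t,p,\tau}(n,k)=\frac{\chi_{t,p}(\kappa(n),k)}{L_k}\,e^{i\tau n2^{-k}}.
$$
Decompose
$$
R_{t,p,\tau}(n,k)=\frac{\chi_{t,p}(\kappa(n),k)}{L_k}+\frac{\chi_{t,p}(\kappa(n),k)}{L_k}\left(e^{i\tau n2^{-k}}-1\right).
$$
The first term is covered by Lemma~\ref{le:triangle-upper}. The second one is of the form $\langle a(n),e_k\rangle$ in $\ell^2$, and since $n<2^{\kappa(n)+1}$,
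$$
\|a(n)\|^2\le\sum_{l=0}^\infty\min\left\{2,|\tau|2^{1-l}\right\}^2\lesssim\log(2+|\tau|).
$$
By (a)--(c), each factor $R_{t,p,\tau}(n_t,\kappa(n_p))$ therefore has $\M$-norm $\lesssim(\log(2+|\tau|))^{1/2}$, and \eqref{eq:paraproduct} implies
$$
\|\vp\|_{M_d}\lesssim\sum_\tau\frac{(\log(2+|\tau|))^{\frac{d-1}2}}{1+\tau^2}\le C(d).
$$

(ii). Let $m=d-1$. It suffices to show that $A\le C(d)\|\vp\|_{M_d}$ whenever $A>0$ is such that
\begin{equation}\label{eq:osc}
|\vp(2n)-\vp(n)|\ge A(\log\log n)^{-m}
\end{equation}
for all large $n$. The hypothesis on the differences gives
\begin{equation}\label{eq:slow}
|\vp(n')-\vp(n)|\le C_\vp\frac{n'-n}{n+1},\quad 0\le n\le n'.
\end{equation}
Let $K=2mN$ with $N$ large, $\Lambda=K^{d+1}$, $u_k=\Lambda^{2k}$ and $v_k=\Lambda^{2k-1}$. On $\{1,\ldots,K\}^{d}$ define
$$
R(k_0,\ldots,k_m)=\vp(2u_{k_0}+V)-\vp(u_{k_0}+V),\qquad V=v_{k_1}+\cdots+v_{k_m}.
$$
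By (a) and (b), $\|R\|_\M\le2\|\vp\|_{M_d}$.

Let $\Delta$ be as in Lemma~\ref{le:triangle-lower}, and put $\delta_k=\vp(2u_k)-\vp(u_k)$. If $\Delta=1$, then $V\le mu_{k_0}/\Lambda$, and if $\Delta=0$, then $V\ge\Lambda u_{k_0}$. In both cases \eqref{eq:slow} shows that $|R-\delta_{k_0}\Delta|\le2mC_\vp/\Lambda$. Thus, by (d),
$$
\|\delta_{k_0}\Delta\|_\M\le2\|\vp\|_{M_d}+\frac{2mC_\vp}K.
$$
For large $N$, \eqref{eq:osc} applies to every $u_k$, and $\log\log u_k\le2\log K$. Hence $|\delta_k|^{-1}\le A^{-1}(2\log K)^m$ for $1\le k\le K$. Multiplying by the function $\delta_{k_0}^{-1}$ of one variable and using Lemma~\ref{le:triangle-lower}, we arrive at
$$
(\log N)^m\le C(m)\frac{(2\log K)^m}A\left(2\|\vp\|_{M_d}+\frac{2mC_\vp}K\right).
$$
The assertion follows by letting $N\to\infty$.
\hfill$\Box$

\medskip

\noindent\emph{Proof of} Theorem~\ref{th:Pisier}. Each $\vp_s$ is bounded, which settles the case $d=1$. Let $d\ge2$. We have $\vp_s(n)=F(n+2)$ for $F(x)=x^i(\log\log(x+2))^{-s}$, and
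$$
|F(x)|+x|F'(x)|+x^2|F''(x)|\lesssim(\log\log(x+2))^{-s},\quad x\ge1.
$$
If $s\ge d-1$, then $\vp_s\in M_d$ by Theorem~\ref{th:Md}(i). Further, $(n+1)|\vp_s(n+1)-\vp_s(n)|$ is bounded for every $s\ge0$, and
$$
\lim_{n\to\infty}|\vp_s(2n)-\vp_s(n)|(\log\log n)^s=|2^i-1|>0.
$$
Hence Theorem~\ref{th:Md}(ii) excludes $\vp_s\in M_d$ when $s<d-1$. In particular, $\vp_{d-1}\in M_d\setminus M_{d+1}$ for every $d\in\N$.
\hfill$\Box$

\medskip

We close with three comments. First, Theorem~\ref{th:Pisier} and \cite[Theorem~1.1]{Pi1} give a second proof that the norms $\|\cdot\|_{\PB_c}$ are pairwise inequivalent, though without the exponent $\alpha(c)$. Second, a direct sum of operators that nearly attain $\|P_K\|_{\PB_c}$ is an operator $T\in\PB_c$ with $\|P_K(T)\|\asymp K^{\alpha(c)}$. By Theorem~\ref{th:Peller}, this $T$ satisfies no estimate $\|P(T)\|\le C\|P\|_{\PB_{c'}}$ with $c'<c$, which is stronger than the failure of similarity established in \cite{KL}. Third, our arguments do not decide whether $\psi_s\in B_c$ at the critical value $s=\frac2\pi\arcsin\frac1c$.

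\end{document}
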